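\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esslim}{ess\,lim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\boldsymbol{A}}
\newcommand{\B}{\boldsymbol{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DM}{\mathcal{DM}^\infty_{\rm loc}}
\newcommand{\Ez}{\mathcal{E}_0}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\begin{document}

\title[Strong traces and uniqueness for $2\times2$ systems]
{Strong traces and uniqueness of Riemann solutions for systems of two conservation laws}
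\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Divergence-measure fields, pairings, conservation laws, strong traces, Riemann problem, relative entropy}
\subjclass[2020]{35L65, 35L67, 26B30}

\begin{abstract}
We prove that bounded finite entropy solutions of genuinely nonlinear $2\times2$ systems with separated characteristic speeds have strong traces on both sides of every Lipschitz curve $x=h(t)$. Using pairings that depend on the choice of a pointwise representative, we also construct curves driven by such a solution. As an application, every Riemann solution of the $p$-system without vacuum is unique and $L^2$-stable among bounded entropy solutions that stay away from vacuum. The shocks may have arbitrary strength, and no bounded variation or trace property is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Daf79,DiP79}, Dafermos and DiPerna turned the entropy inequality
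\begin{equation}\label{f:ent}
\partial_t\eta(U)+\partial_x q(U)\le 0
\end{equation}
for a system of conservation laws
\begin{equation}\label{f:sys}
\partial_t U+\partial_x f(U)=0
\end{equation}
into a method for comparing a bounded weak solution with a more regular one. Chen and Frid \cite{CF99} later read \eqref{f:ent} as the statement that $\A=(\eta(U),q(U))$ is a bounded divergence-measure field. Such a field has \textsl{weak normal traces} $T^\pm\A$ on the two sides of a Lipschitz curve $x=h(t)$, however much $U$ oscillates.

The method gives uniqueness among all bounded entropy solutions if the reference solution is Lipschitz or, in gas dynamics, consists of rarefaction waves \cite{CF01,CFL}. When shocks are present, the available theorems restrict the competitors. They treat functions of bounded variation \cite{DiP79,CF01,CFL,BDL}, solutions with a \textsl{strong trace property} \cite{LV,KV16,Vas16,Kru,CKV}, or inviscid limits of the Navier--Stokes equations \cite{KV21}.

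The reason is that the Rankine--Hugoniot conditions concern two \textsl{states}, and weak normal traces do not provide them. Strong traces are known for scalar laws \cite{Vas01,DOW,Pan}. Golding \cite{Gol} obtained them for isentropic gas dynamics with $\gamma=3$, and pointed out that his results do not yield unconditional uniqueness; see also \cite{AMT26}. For general genuinely nonlinear $2\times2$ systems, Ancona, Marconi and Talamini \cite{AMT24} proved a Liouville theorem in the plane, which gives vanishing mean oscillation outside a set of codimension one, and Talamini \cite{Tal} proved strong continuity in time. To our knowledge, two questions have remained open: whether strong traces exist on curves $x=h(t)$ for these systems, and whether a shock of the $p$-system is the only bounded entropy solution with its initial datum. The aim of this paper is to answer both.

\medskip
Our starting point is the family of pairings of Crasta, De Cicco and Malusa \cite{CDM}. Let $\chi$ be the characteristic function of $\{x>h(t)\}$. Since $\Div\A$ may charge the curve, the value $\lambda(t)\in[0,1]$ assigned to $\chi$ there matters, and each such \textsl{selection} gives its own pairing
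\begin{equation}\label{f:pair0}
(\A,D\chi)_\lambda=\big[(1-\lambda)\,T^+\A+\lambda\,T^-\A\big]\,dt .
\end{equation}
In \cite{CDM} the extreme selections are reached by one-sided approximation, and the freedom in $\lambda$ is used to obtain semicontinuity. Here we approximate $\chi$ by functions whose transition layer is moved by the solution itself. The layer may cross the limit curve in an uncontrolled way, but it still produces a pairing \eqref{f:pair0}, with one selection $\lambda$ for all the entropies. The resulting identities determine enough of the states seen inside the layer.

\medskip
We consider genuinely nonlinear $2\times2$ systems whose two characteristic speeds have disjoint ranges. Let $U$ be a bounded weak solution whose entropy productions are measures. We prove that for every Lipschitz function $h$ there are $U_\pm$ such that
\begin{equation}\label{f:trace0}
\esslim_{y\to0^+}\int|U(t,h(t)\pm y)-U_\pm(t)|\,dt=0 .
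\end{equation}
This is weaker than the property assumed in \cite{LV,Kru,CKV}, where a supremum in $y$ stands inside the integral. That supremum is used to construct a curve which follows the shock. We show that, for a suitable class of velocities $b$, one can do without it and solve
\begin{equation}\label{f:fil0}
\dot h=(1-\lambda)\,b(U_+)+\lambda\,b(U_-),
\end{equation}
where $\lambda$ is the selection appearing in \eqref{f:pair0}.

As a consequence, if $\overline U$ is any Riemann solution of the $p$-system without vacuum and $U$ is any bounded entropy solution away from vacuum, then
\begin{equation}\label{f:stab0}
\|U(t)-\overline U(t)\|_{L^2}^2\le C\big(\eps^2+\sqrt t\,\eps\big),
\qquad \eps:=\|U(0)-\overline U(0)\|_{L^2}.
\end{equation}
In particular, $U=\overline U$ if the initial data agree.

These results have two limits. Vacuum is excluded, so they do not cover every solution of gas dynamics built by compensated compactness. Moreover, all entropy productions must be measures, which is not known to follow from a single inequality \eqref{f:ent}.

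\medskip
The paper is organized as follows. Section~\ref{s:prelim} collects the known facts we need. Section~\ref{s:entropy} shows what the fluxes of all entropies say about a measure on the state space, and Section~\ref{s:windows} identifies the selection generated by a moving layer. In Section~\ref{s:traces} we prove \eqref{f:trace0}. We follow the blow-up scheme of \cite{Vas01} and, as in \cite{AMT24}, we use entropies supported near the extreme values of a Riemann invariant; the new step is a rigidity result in a half-plane. Equation \eqref{f:fil0} is solved in Section~\ref{s:curves}.

The main application, estimate \eqref{f:stab0}, is Theorem~\ref{t:stab} in Section~\ref{s:stab}. Its algebraic part is a version of the weighted relative entropy argument of \cite{LV,KV16,Vas16,Kru}, which we prove in the form we need.

\section{Notation and preliminary results}\label{s:prelim}

Points of $\R^2$ are written $(t,x)$, and $\Omega\subset\R^2$ is an open set. The letters $C$ and $\gamma$ denote positive constants that may change from line to line.

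\subsection{Weak normal traces and pairings}

The space $\DM(\Omega)$ consists of the locally bounded fields $\A=(A_0,A_1)$ such that $\Div\A=\partial_tA_0+\partial_xA_1$ is a Radon measure.

Let $I$ be a bounded open interval and let $h\colon I\to\R$ be Lipschitz, with graph $\Gamma\Subset\Omega$. We set
\[
\Omega^\pm:=\{(t,x)\in\Omega:\ t\in I,\ \pm(x-h(t))>0\},
\]
and for $g\in L^\infty(I)$ we regard $g\,dt$ as a measure carried by $\Gamma$. For $\A\in\DM(\Omega)$ there are $T^\pm\A\in L^\infty(I)$ such that
\begin{equation}\label{f:GG}
\int_{\Omega^\pm}\A\cdot\nabla\varphi\,dx\,dt+\int_{\Omega^\pm}\varphi\,d\Div\A
=\mp\int_I T^\pm\A(t)\,\varphi(t,h(t))\,dt
\end{equation}
for every Lipschitz $\varphi$ with compact support in $\Omega\cap(I\times\R)$; see \cite{Anz,CF99} and \cite[Theorem~6.3]{CDM}. If $\A$ is continuous, then $T^\pm\A=A_1-\dot hA_0$ on $\Gamma$. Adding the two formulas gives
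\begin{equation}\label{f:jump}
\Div\A=(T^+\A-T^-\A)\,dt\qquad\text{on }\Gamma .
\end{equation}

Given a Borel function $\lambda\colon I\to[0,1]$, let $\chi^\lambda$ be equal to $1$ in $\Omega^+$, to $0$ in $\Omega^-$, and to $\lambda$ on $\Gamma$. The \textsl{$\lambda$-pairing} of \cite[Definition~4.1]{CDM} is
\[
(\A,D\chi)_\lambda:=\Div(\chi\A)-\chi^\lambda\Div\A .
\]
By \eqref{f:GG} and \eqref{f:jump} it is given by \eqref{f:pair0}; see also \cite[Proposition~4.7]{CDM}.

\subsection{Systems of two conservation laws}

Let $f$ be a smooth flux, defined near a compact set $K\subset\R^2$, and let $c_1,c_2$ be the eigenvalues of $Df$. We assume that there are Riemann invariants $w_1,w_2$, with $\nabla w_i\,Df=c_i\nabla w_i$, which form a smooth system of coordinates near $K$ and map $K$ onto a closed rectangle. We identify a state with its coordinates and write $\partial_i=\partial/\partial w_i$. Our hypotheses are:
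\begin{itemize}
\item[(H1)] $\max_K c_1<\min_K c_2$;
\item[(H2)] $\partial_1c_1\neq0$ and $\partial_2c_2\ne0$ in $K$.
\end{itemize}
They hold in a small rectangle around any state at which a $2\times2$ system is strictly hyperbolic and genuinely nonlinear. For the $p$-system no smallness is needed (see Section~\ref{s:stab}).

An \textsl{entropy pair} is a map $E=(\eta,q)\in C^2(K;\R^2)$ such that
\begin{equation}\label{f:epair}
\partial_iq=c_i\,\partial_i\eta,\qquad i=1,2 .
\end{equation}
Constants are entropy pairs, and so are the components of $(U,f(U))$. The flux of $E$ across a line of speed $s$ is
\[
E_s(V):=q(V)-s\,\eta(V).
\]
We fix a countable set $\Ez$ of entropy pairs which is dense among all of them for the uniform norm.

\subsection{Finite entropy solutions}

\begin{definition}
A weak solution $U\colon\Omega\to K$ of \eqref{f:sys} is a \textsl{finite entropy solution} if
\[
\A_E:=(\eta(U),q(U))\in\DM(\Omega)
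\]
for every entropy pair $E=(\eta,q)$.
\end{definition}

We shall use the compactness theorem of DiPerna \cite{DiP83} (see also \cite{Ser,Daf}) in the following form.

\begin{theorem}\label{t:comp}
Assume {\rm(H1)} and {\rm(H2)}. Let $U_k\colon\Omega\to K$ be measurable, and suppose that for every $(\eta,q)\in\Ez$ the distributions $\partial_t\eta(U_k)+\partial_xq(U_k)$ are measures, locally bounded uniformly in $k$. Then a subsequence of $(U_k)$ converges in $L^1_{\rm loc}(\Omega)$.
\end{theorem}

Indeed, by Murat's lemma and the div-curl lemma, the Young measures of $(U_k)$ satisfy Tartar's commutation relations for the pairs in $\Ez$, hence for all pairs. DiPerna proved that they are then Dirac masses.

\medskip
Hypotheses (H1) and (H2) are in force in Sections~\ref{s:entropy}--\ref{s:curves}.

\section{Some remarks on entropy pairs}\label{s:entropy}

We first build entropies that vanish on one side of a level line of a Riemann invariant. Constructions of this kind are classical \cite{Ser,PT}. Throughout, $\{i,j\}=\{1,2\}$.

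\begin{lemma}\label{l:entropies}
There is $\delta>0$ such that the following hold.
\begin{itemize}
\item[(i)] For every $\ell\in w_j(K)$ there are entropy pairs $E^{\pm,\ell}=(\eta^\pm,q^\pm)$ which vanish where $\pm(w_j-\ell)\le0$ and satisfy
\[
\eta^\pm>0,\quad q^\pm/\eta^\pm\in c_j(K)\qquad\text{where }0<\pm(w_j-\ell)\le\delta .
\]
\item[(ii)] For every $\overline V=(\overline w_1,\overline w_2)\in K$ and $g\in C^\infty(\R)$ there is an entropy pair which, on the line $w_j=\overline w_j$, is given by
\[
\eta=\int_{\overline w_i}^{w_i}g(\xi)\,d\xi,\qquad
q=\int_{\overline w_i}^{w_i}c_i(\xi)\,g(\xi)\,d\xi .
\]
Here $c_i(\xi)$ is the value of $c_i$ at the point of the line with $w_i=\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
A smooth function $\eta$ admits a flux $q$ as in \eqref{f:epair} if and only if
\begin{equation}\label{f:goursat}
\partial_1\partial_2\eta=\alpha\,\partial_1\eta+\beta\,\partial_2\eta,
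\qquad
\alpha:=\frac{\partial_2c_1}{c_2-c_1},\quad \beta:=-\frac{\partial_1c_2}{c_2-c_1}.
\end{equation}
The Goursat problem for this linear equation, with smooth compatible data on a horizontal and a vertical line, has a smooth solution in the rectangle. Its derivatives are bounded in terms of the data, uniformly in the position of the lines. This proves (ii).

To prove (i), say for $j=2$, prescribe $\eta=0$ on $L:=\{w_2=\ell\}$ and $\eta=(w_2-\ell)^3$ on a vertical side of the rectangle. Differentiating \eqref{f:goursat} in $w_2$, we find successively for $n=1,2,3$ that
\[
\partial_1(\partial_2^n\eta)=\beta\,\partial_2^n\eta\qquad\text{on }L .
\]
Hence $\partial_2\eta=\partial_2^2\eta=0$ and $\partial_2^3\eta\ge\gamma$ on $L$, with $\gamma$ independent of $\ell$. By Taylor's formula, $\partial_2\eta>0$ for $0<|w_2-\ell|\le\delta$, with $\delta$ independent of $\ell$.

The flux $q$ is constant on $L$, and we take it to be zero there. Then
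\[
\eta=\int_\ell^{w_2}\partial_2\eta,\qquad q=\int_\ell^{w_2}c_2\,\partial_2\eta ,
\]
so $q/\eta$ is a weighted mean of values of $c_2$ when $0<|w_2-\ell|\le\delta$. Both functions vanish on $L$ together with their first and second derivatives. Therefore $E^{\pm,\ell}:=\pm(\eta,q)\,\chi_{\{\pm(w_2-\ell)>0\}}$ are of class $C^2$ and have the required properties.
\end{proof}

The next lemma concerns a mixture of states and speeds that has the same entropy fluxes as a single state.

\begin{lemma}\label{l:pin}
Let $J$ be a compact interval with $J\cap c_j(K)=\emptyset$, let $\overline V\in K$, and let $\nu$ be a finite nonnegative measure on $K\times J$. Assume that
\begin{equation}\label{f:pin}
\int E_s(V)\,d\nu(V,s)=0\qquad\text{for every entropy pair with }E(\overline V)=0 .
\end{equation}
Then, for $\nu$-a.e.\ $(V,s)$, either $V=\overline V$ or both $c_i(V)$ and $c_i(\overline V)$ belong to $J$. If $J$ is a single point, then $V=\overline V$ for $\nu$-a.e.\ $(V,s)$.
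\end{lemma}

\begin{proof}
We may assume $\nu\neq0$. Let $\ell^*$ be the maximum of $w_j$ on the support of $\nu$. Suppose that $\ell^*>\overline w_j$, and choose $\ell$ with $\max\{\overline w_j,\ell^*-\delta\}<\ell<\ell^*$. The pair $E^{+,\ell}$ vanishes at $\overline V$. On the support of $\nu$, its flux is zero where $w_j\le\ell$. Where $w_j>\ell$ it equals $\eta^+(q^+/\eta^+-s)$, which has a fixed strict sign. This contradicts \eqref{f:pin}. Arguing in the same way with $E^{-,\ell}$, we see that $\nu$ is concentrated on the line $w_j=\overline w_j$.

Now let $\xi_0>\overline w_i$ be a point of this line with $c_i(\xi_0)\notin J$. Choose $g\ge0$ with $g(\xi_0)>0$, supported in an interval to the right of $\overline w_i$ on which $c_i\notin J$. The pair in Lemma~\ref{l:entropies}(ii) has flux
\[
E_s=\int_{\overline w_i}^{w_i}(c_i(\xi)-s)\,g(\xi)\,d\xi .
\]
This does not change sign and is nonzero for $w_i\ge\xi_0$. Hence $\nu(\{w_i\ge\xi_0\})=0$. The case $\xi_0<\overline w_i$ is symmetric.

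Letting $\xi_0$ vary among the rationals, we conclude that for $\nu$-a.e.\ $(V,s)$ with $V\ne\overline V$ we have $c_i\in J$ on the whole segment joining $\overline V$ to $V$. By (H2), this cannot happen if $J$ is a point.
\end{proof}

\section{Selections generated by moving windows}\label{s:windows}

Let $h\colon I\to\R$ be Lipschitz, with graph $\Gamma\Subset\Omega$, and let $J$ be a compact interval.

\begin{definition}[Windows]
A \textsl{sequence of windows} for $h$, with speeds in $J$, is a sequence of intervals
\[
W_k(t):=\big(h_k(t),h_k(t)+\eps_k\big),\qquad t\in I,
\]
where $\eps_k\to0^+$, the functions $h_k$ are Lipschitz with $\dot h_k\in J$ a.e., and $h_k\to h$ uniformly. We set
\begin{gather*}
W_k^\pm(t):=\{x\in W_k(t):\ \pm(x-h(t))>0\},\\
\phi_k(t,x):=\min\Big\{1,\frac{(x-h_k(t))^+}{\eps_k}\Big\},\qquad
\lambda_k(t):=\phi_k(t,h(t)).
\end{gather*}
\end{definition}

Thus $\phi_k$ approximates $\chi$, and $\lambda_k(t)$ is the fraction of the window lying to the left of $\Gamma$. No relation between $\eps_k$ and $|h_k-h|$ is required.

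\begin{proposition}\label{p:select}
Let $\A\in\DM(\Omega)$, and assume that $\lambda_k\to\lambda$ weakly$^*$ in $L^\infty(I)$. Then, for every $\zeta\in C_c^1(I)$,
\begin{equation}\label{f:select}
\begin{aligned}
\lim_k\int_{\Omega^+}\zeta\,\A\cdot\nabla\phi_k\,dx\,dt&=\int_I\zeta\,(1-\lambda)\,T^+\A\,dt,\\
\lim_k\int_{\Omega^-}\zeta\,\A\cdot\nabla\phi_k\,dx\,dt&=\int_I\zeta\,\lambda\,T^-\A\,dt .
\end{aligned}
\end{equation}
In particular, $\A\cdot\nabla\phi_k$ converges weakly$^*$ to the pairing $(\A,D\chi)_\lambda$.
\end{proposition}

\begin{proof}
In $\Omega^+$, the function $\zeta(1-\phi_k)$ vanishes outside a strip $\{h(t)<x<h(t)+\delta_k\}$ with $\delta_k\to0$. After multiplication by a cut-off equal to $1$ near $\Gamma$, it can be used in \eqref{f:GG}. For large $k$ we get
\[
\begin{split}
\int_{\Omega^+}\zeta\,\A\cdot\nabla\phi_k\,dx\,dt
={}&\int_I\zeta\,(1-\lambda_k)\,T^+\A\,dt
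+\int_{\Omega^+}\dot\zeta\,(1-\phi_k)A_0\,dx\,dt\\
&+\int_{\Omega^+}\zeta\,(1-\phi_k)\,d\Div\A .
\end{split}
\]
The strips do not contain $\Gamma$, so the last two integrals tend to zero by dominated convergence. The second limit is obtained in the same way, using $\zeta\phi_k$ in $\Omega^-$.

The measures $\A\cdot\nabla\phi_k$ have bounded mass and their supports shrink to $\Gamma$. Hence the last assertion follows from \eqref{f:select} and \eqref{f:pair0}.
\end{proof}

\begin{corollary}\label{c:young}
Let $U$ be a finite entropy solution in $\Omega$, and let $(W_k)$ be a sequence of windows for $h$ with speeds in $J$. Up to a subsequence, there are a Borel function $\lambda\colon I\to[0,1]$ and measurable families of nonnegative measures $\nu_t^+$, $\nu_t^-$ on $K\times J$, of masses $1-\lambda(t)$ and $\lambda(t)$ respectively, such that
\begin{equation}\label{f:young}
\lim_k\int_I\frac1{\eps_k}\int_{W_k^\pm(t)}G\big(t,U(t,x),\dot h_k(t)\big)\,dx\,dt
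=\int_I\int G(t,V,s)\,d\nu_t^\pm\,dt
\end{equation}
for every bounded $G$ that is measurable in $t$ and continuous in $(V,s)$. Moreover, for every entropy pair $E$ and a.e.\ $t\in I$,
\begin{equation}\label{f:flux}
\int E_s(V)\,d\nu_t^+=(1-\lambda(t))\,T^+\A_E(t),\qquad
\int E_s(V)\,d\nu_t^-=\lambda(t)\,T^-\A_E(t).
\end{equation}
\end{corollary}

\begin{proof}
The integrals on the left of \eqref{f:young} define measures on $I\times K\times J$ whose marginals on $I$ are $(1-\lambda_k)\,dt$ and $\lambda_k\,dt$. We take weak$^*$ limits of these measures and of $\lambda_k$, and disintegrate. This gives \eqref{f:young} for continuous $G$. The general case follows by approximation in $L^1(I;C(K\times J))$, because the marginals are bounded by $dt$.

Finally, $\A_E\cdot\nabla\phi_k$ equals $\eps_k^{-1}E_{\dot h_k}(U)$ in the window and vanishes outside it. Thus \eqref{f:flux} is \eqref{f:select} for $\A=\A_E$.
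\end{proof}

\section{Strong traces for finite entropy solutions}\label{s:traces}

This section is devoted to the proof of \eqref{f:trace0}. We begin with a fact about divergence-free fields in the half-plane $H:=\{(t,y):y>0\}$.

We call a locally bounded field $\B=(\rho,m)$ on $H$ a \textsl{stream with flux $\theta\in\R$} if $|\rho|\le Cm$ a.e.\ for some $C>0$, and
\begin{equation}\label{f:stream}
\int_H\B\cdot\nabla\psi\,dy\,dt=-\theta\int_\R\psi(t,0)\,dt
\end{equation}
for every Lipschitz $\psi$ with compact support in $\R^2$. The next lemma says that two streams crossing the boundary at constant rates must overlap. Its proof uses a potential, as is customary for one-dimensional transport equations \cite{BJ}.

\begin{lemma}\label{l:streams}
The following hold.
\begin{itemize}
\item[(i)] A nonzero stream has positive flux.
\item[(ii)] Two nonzero bounded streams $\B_1=(\rho_1,m_1)$, $\B_2=(\rho_2,m_2)$ cannot satisfy $m_1m_2=0$ a.e.\ in $H$.
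\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\psi:=(r-|t|-(C+1)|y|)^+$. On $H\cap\{\psi>0\}$ we have $\B\cdot\nabla\psi\le-m$. Hence
\[
\theta r^2\ge\int_{H\cap\{\psi>0\}}m\,dy\,dt ,
\]
and the right-hand side is positive for large $r$.

(ii) Suppose that $m_1m_2=0$ a.e. By (i) we may assume that both fluxes equal $1$. Then $\B_1-\B_2$, extended by zero, is divergence-free in $\R^2$. Therefore there is a Lipschitz function $\Psi$, vanishing for $y\le0$, such that
\[
\partial_t\Psi=m_2-m_1,\qquad \partial_y\Psi=\rho_1-\rho_2\qquad\text{a.e.\ in }H .
\]
Where $m_1>0$ we have $\B_2=0$, and where $m_1=0$ we have $\B_1=0$. In both cases $\B_1\cdot\nabla\Psi=0$.

Using $\Psi^2\psi$ as a test function in \eqref{f:stream}, we find that $\Psi^2\B_1$ is a stream with flux zero. By (i) it vanishes. Thus $\Psi=0$ a.e.\ on $\{m_1>0\}$, and so $\nabla\Psi=0$ a.e.\ on this set. But there $\partial_t\Psi=-m_1\ne0$. Hence $\B_1=0$, a contradiction.
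\end{proof}

\begin{proposition}[Rigidity in a half-plane]\label{p:rigid}
Let $\sigma\in\R$, $H_\sigma:=\{x>\sigma t\}$, and let $V\colon H_\sigma\to K$ be measurable. Assume that for every entropy pair $E=(\eta,q)$ there is $\theta_E\in\R$ such that
\begin{equation}\label{f:half}
\int_{H_\sigma}\big[\eta(V)\,\partial_t\varphi+q(V)\,\partial_x\varphi\big]\,dx\,dt
=-\theta_E\int_\R\varphi(t,\sigma t)\,dt
\qquad\forall\varphi\in C_c^1(\R^2).
\end{equation}
Then $V$ is constant, and $\theta_E=E_\sigma(V)$.
\end{proposition}

\begin{proof}
By mollification, \eqref{f:half} holds for Lipschitz test functions. In the variables $(t,y)=(t,x-\sigma t)$, it says that $\B_E:=(\eta(V),E_\sigma(V))$ satisfies \eqref{f:stream}. By (H1) we can choose $j$ with $\sigma\notin c_j(K)$.

Suppose that $w_j(V)$ is not constant, and let $\ell_*<\ell^*$ be its essential infimum and supremum. Choose $\ell_*<\ell_1<\ell_2<\ell^*$ with $\ell_1<\ell_*+\delta$ and $\ell_2>\ell^*-\delta$. By Lemma~\ref{l:entropies}(i), the fields $\B_E$ associated with $E^{-,\ell_1}$ and $E^{+,\ell_2}$ are, up to sign, nonzero bounded streams. They vanish outside the disjoint sets $\{w_j(V)<\ell_1\}$ and $\{w_j(V)>\ell_2\}$, which contradicts Lemma~\ref{l:streams}(ii). Hence $w_j(V)$ is a constant $\overline w_j$.

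Suppose now that $w_i(V)$ is not constant. By (H2), we can choose $\xi_1<\overline w_i<\xi_2$ strictly between its essential bounds, with $c_i(\xi_1)\ne\sigma$ and $c_i(\xi_2)\ne\sigma$ on the line $w_j=\overline w_j$. For $n=1,2$, let $g_n\ge0$ satisfy $g_n(\xi_n)>0$ and be supported in a compact interval which does not contain $\overline w_i$ and on which $c_i\ne\sigma$. The pairs given by Lemma~\ref{l:entropies}(ii) produce, up to sign, two nonzero bounded streams. They vanish outside $\{w_i(V)<\overline w_i\}$ and $\{w_i(V)>\overline w_i\}$ respectively, and we reach the same contradiction.

Thus $V$ is constant, and the value of $\theta_E$ follows by integrating by parts in \eqref{f:half}.
\end{proof}

\begin{theorem}[Strong traces]\label{t:trace}
Assume {\rm(H1)} and {\rm(H2)}. Let $U$ be a finite entropy solution in $\Omega$, and let $h\colon I\to\R$ be Lipschitz, with graph $\Gamma\Subset\Omega$. Then there are measurable functions $U_\pm\colon I\to K$ such that
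\begin{equation}\label{f:trace}
\esslim_{y\to0^+}\int_I|U(t,h(t)\pm y)-U_\pm(t)|\,dt=0 .
\end{equation}
Moreover, for every entropy pair $E$,
\begin{equation}\label{f:trE}
T^\pm\A_E(t)=E_{\dot h(t)}(U_\pm(t))\qquad\text{for a.e.\ }t\in I .
\end{equation}
\end{theorem}

\begin{proof}
The reflection $x\mapsto-x$ preserves the hypotheses, so we consider only the right side of $\Gamma$.

\smallskip
\textit{Step 1: the weak traces are the fluxes of a state.}
Almost every $t_0\in I$ has the following properties. The function $h$ is differentiable at $t_0$. For every $E\in\Ez$, $t_0$ is a Lebesgue point of $T^+\A_E$, and
\begin{equation}\label{f:small}
|\Div\A_E|\big(\Omega^+\cap B_r(t_0,h(t_0))\big)=o(r)\qquad\text{as }r\to0 .
\end{equation}
Here \eqref{f:small} holds because $\Omega^+$ is disjoint from $\Gamma$; see \cite[Theorem~2.56 and (2.41)]{AFP}.

Fix such a $t_0$, let $\sigma:=\dot h(t_0)$, and set
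\[
U_r(t,x):=U(t_0+rt,\,h(t_0)+rx),\qquad h_r(t):=\frac{h(t_0+rt)-h(t_0)}{r}.
\]
Then $h_r(t)\to\sigma t$ locally uniformly. By \eqref{f:small}, for each $E\in\Ez$ the entropy production of $U_r$ tends to zero in total variation on bounded subsets of $\{x>h_r(t)\}$. By Theorem~\ref{t:comp} and a diagonal argument, $U_r\to V$ in $L^1_{\rm loc}(H_\sigma)$ along some sequence $r\to0$.

Rescaling \eqref{f:GG} and passing to the limit, we obtain \eqref{f:half} for $E\in\Ez$, with $\theta_E=T^+\A_E(t_0)$. The set of pairs satisfying \eqref{f:half} for some $\theta_E$ is closed under uniform convergence, so it contains all entropy pairs. By Proposition~\ref{p:rigid}, $V$ is a constant, which we call $U_+(t_0)$, and
\begin{equation}\label{f:state}
T^+\A_E(t_0)=E_{\dot h(t_0)}(U_+(t_0))\qquad\forall E\in\Ez .
\end{equation}

\smallskip
\textit{Step 2: strong convergence.}
Let $y_k\to0^+$ and $\eps_k\to0^+$. We apply Corollary~\ref{c:young} with $h_k=h+y_k$. These windows lie to the right of $\Gamma$, so $\lambda=0$ and $\nu_t^+$ is a probability measure. The choice $G=|s-\dot h(t)|$ shows that $\nu_t^+$ is concentrated on $\{s=\dot h(t)\}$. By \eqref{f:flux} and \eqref{f:state}, for a.e.\ $t$,
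\[
\int E_s(V)\,d\nu_t^+=E_{\dot h(t)}(U_+(t))
\]
for all $E\in\Ez$, hence for all entropy pairs. By (H1), $\dot h(t)$ lies outside one of the intervals $c_j(K)$. Lemma~\ref{l:pin}, with $J=\{\dot h(t)\}$, shows that $\nu_t^+$ is the Dirac mass at $(U_+(t),\dot h(t))$. In particular $U_+$ is measurable, and \eqref{f:trE} follows from \eqref{f:flux}.

Let $\omega(y):=\int_I|U(t,h(t)+y)-U_+(t)|\,dt$. Taking $G=|V-U_+(t)|$ in \eqref{f:young}, we get
\[
\frac1{\eps_k}\int_{y_k}^{y_k+\eps_k}\omega(y)\,dy\to0
\]
along a subsequence. If \eqref{f:trace} failed, we could choose Lebesgue points $y_k\to0^+$ of $\omega$ with $\omega(y_k)\ge\gamma>0$, and then $\eps_k$ so small that all these averages exceed $\gamma/2$. This contradiction completes the proof.
\end{proof}

\begin{example}
Hypothesis (H2) cannot be dropped. Consider the system $\partial_tw_1=0$, $\partial_tw_2+\partial_xw_2=0$, and the solution $w_1=\sin(1/x)$, $w_2=0$. Every entropy flux depends on $w_2$ only, so all entropy productions vanish. Yet there is no strong trace on the line $x=0$.
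\end{example}

\section{Curves driven by finite entropy solutions}\label{s:curves}

We now solve \eqref{f:fil0} by averaging the velocity over a window. The approximate curves may stay at a distance from their limit which is much larger than the width of the window. For this reason \eqref{f:trace} does not control the states they meet, and we rely on the identities \eqref{f:flux} instead.

\begin{theorem}\label{t:curve}
Let $U$ be a finite entropy solution in $(0,\infty)\times\R$. Let $J$ be a compact interval with $J\cap c_2(K)=\emptyset$, and let $b\colon K\to J$ be continuous and constant on $\{V\in K:\ c_1(V)\in J\}$. Then there are a Lipschitz function $h\colon[0,\infty)\to\R$, with $h(0)=0$, and a Borel function $\lambda\colon(0,\infty)\to[0,1]$ such that
\begin{equation}\label{f:fil}
\dot h(t)=(1-\lambda(t))\,b(U_+(t))+\lambda(t)\,b(U_-(t))\qquad\text{for a.e.\ }t>0,
\end{equation}
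where $U_\pm$ are the traces of $U$ on the graph of $h$.
\end{theorem}

\begin{proof}
Let $\eps_k\to0^+$, and let $h_k$ solve
\begin{equation}\label{f:ode}
\dot h_k(t)=\frac1{\eps_k}\int_{h_k(t)}^{h_k(t)+\eps_k}b(U(t,x))\,dx,\qquad h_k(0)=0 .
\end{equation}
The right-hand side is measurable in $t$, Lipschitz in $h_k$, and takes values in $J$. Hence the solution exists for all times. Up to a subsequence, $h_k\to h$ locally uniformly and $\dot h_k\to\dot h$ weakly$^*$.

It is enough to find $\lambda$ on each interval $I\Subset(0,\infty)$. Let $\lambda$ and $\nu_t^\pm$ be given by Corollary~\ref{c:young}. From \eqref{f:ode} and \eqref{f:young},
\begin{equation}\label{f:speed}
\dot h(t)=\int b(V)\,d\nu_t^++\int b(V)\,d\nu_t^-\qquad\text{for a.e.\ }t\in I .
\end{equation}
By \eqref{f:flux} and \eqref{f:trE}, for a.e.\ $t$,
\[
\int E_s(V)\,d\nu_t^+=(1-\lambda)\,E_{\dot h}(U_+),\qquad
\int E_s(V)\,d\nu_t^-=\lambda\,E_{\dot h}(U_-)
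\]
for all $E\in\Ez$, hence for all entropy pairs. Thus $\nu_t^\pm$ satisfies \eqref{f:pin} with $\overline V=U_\pm(t)$.

By Lemma~\ref{l:pin}, for $\nu_t^\pm$-a.e.\ $(V,s)$, either $V=U_\pm(t)$ or both states belong to $\{c_1\in J\}$. In either case $b(V)=b(U_\pm(t))$. Since $\nu_t^+$ and $\nu_t^-$ have masses $1-\lambda(t)$ and $\lambda(t)$, \eqref{f:speed} reduces to \eqref{f:fil}.
\end{proof}

\section{Stability results}\label{s:stab}

In this section we consider the $p$-system for $U=(v,u)$,
\begin{equation}\label{f:psys}
\partial_tv-\partial_xu=0,\qquad \partial_tu+\partial_xp(v)=0,
\end{equation}
where $p\in C^\infty(0,\infty)$, $p'<0$ and $p''>0$. This includes $p(v)=v^{-\gamma_0}$ for every $\gamma_0\ge1$. The characteristic speeds are $c_1=-c(v)$ and $c_2=c(v)$, where $c:=\sqrt{-p'}$ is strictly decreasing. The energy pair is
\[
E^*:=\big(\tfrac12u^2+P(v),\ u\,p(v)\big),\qquad P'=-p .
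\]
For $\overline V=(\overline v,\overline u)$, the relative entropy and its flux are
\begin{gather*}
\eta(V|\overline V):=\tfrac12(u-\overline u)^2+P(v)-P(\overline v)+p(\overline v)(v-\overline v),\\
q(V|\overline V):=(u-\overline u)\big(p(v)-p(\overline v)\big).
\end{gather*}
For fixed $\overline V$, they differ from $E^*$ by a constant and a linear combination of the components of $(V,f(V))$.

We fix a box $Q=[v_0,v_1]\times[-M,M]$ with $v_0>0$. For $V,\overline V\in Q$ we have
\begin{equation}\label{f:equiv}
\gamma|V-\overline V|^2\le\eta(V|\overline V)\le C|V-\overline V|^2,\qquad
|q(V|\overline V)|\le C_0\,\eta(V|\overline V).
\end{equation}

\begin{definition}\label{d:sol}
A weak solution $U\colon(0,\infty)\times\R\to Q$ of \eqref{f:psys} is an \textsl{entropy solution with datum $U_0$} if:
\begin{itemize}
\item[(a)] $\Div\A_{E^*}\le0$;
\item[(b)] $\Div\A_E$ is a Radon measure for every $C^2$ entropy pair $E$ defined near $Q$;
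\item[(c)] $\esslim_{t\to0^+}U(t)=U_0$ in $L^1_{\rm loc}(\R)$.
\end{itemize}
\end{definition}

Conditions (a) and (b) hold for entropy solutions in the sense of Lax, that is, if \eqref{f:ent} is satisfied for every entropy which is convex on $Q$. Indeed, any $C^2$ entropy becomes convex after adding a large multiple of the energy, and a distribution with a sign is a measure.

The previous sections apply to these solutions. To see this, modify $c$ outside $[v_0/2,2v_1]$, keeping $c>0$ and $c'<0$, so that its integral diverges both at $0$ and at $\infty$. The Riemann invariants $u\pm\int_1^vc$ then map $(0,\infty)\times\R$ diffeomorphically onto $\R^2$. We let $K$ be the preimage of a rectangle that contains the image of $Q$ in its interior. Then (H1) and (H2) hold, and $U$ is a finite entropy solution of the modified system.

By \eqref{f:jump} and \eqref{f:trE}, the traces of $U$ on a Lipschitz curve satisfy, for a.e.\ $t$ and with $s=\dot h(t)$,
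\begin{equation}\label{f:RH}
s[v]=-[u],\qquad s[u]=[p(v)],\qquad E^*_s(U_+)\le E^*_s(U_-).
\end{equation}
Brackets denote the right value minus the left one. We call a triple $(U_-,U_+,s)$ \textsl{admissible} if it satisfies \eqref{f:RH}.

\medskip
For $V=(v,u)$ and $0\le\tau<v$, we parametrize the $1$-shock curve by
\[
\sigma(V,\tau):=-\Big(\int_0^1c(v-r\tau)^2\,dr\Big)^{1/2},\qquad
S(V,\tau):=\big(v-\tau,\ u+\tau\,\sigma(V,\tau)\big).
\]
These maps are smooth, $\sigma(V,0)=c_1(V)$, and $\partial_\tau\sigma<0$. The following facts are classical. Identity \eqref{f:dip} goes back to DiPerna \cite{DiP79}; see also \cite{LV}.

\begin{lemma}\label{l:hug}
The following hold.
\begin{itemize}
\item[(i)] If $(V_-,V_+,s)$ is admissible, $V_-\ne V_+$ and $s<0$, then $\tau:=v_--v_+>0$, $V_+=S(V_-,\tau)$, and $s=\sigma(V_-,\tau)>c_1(V_+)$.
\item[(ii)] For $\tau>0$ we have $\partial_\tau\eta(V|S(V,\tau))>0$.
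\item[(iii)] For every $\overline V$, writing $S=S(V,\tau)$ and $\sigma=\sigma(V,\tau)$,
\begin{equation}\label{f:dip}
\partial_\tau\big[q(S|\overline V)-\sigma\,\eta(S|\overline V)\big]
=\partial_\tau\sigma\,\big[\eta(V|S)-\eta(V|\overline V)\big].
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The two equalities in \eqref{f:RH} give $[v]\neq0$, $s^2=-[p]/[v]$, and
\[
E_s^*(V_+)-E_s^*(V_-)=s\Big(\int_{v_-}^{v_+}p\,dv-\frac{p(v_-)+p(v_+)}2\,[v]\Big).
\]
Since $p$ is strictly convex and $s<0$, this is positive if $v_+>v_-$. Hence $v_+<v_-$. Then $s^2$ is the mean of $c^2$ on $[v_+,v_-]$, which is less than $c(v_+)^2$.

(ii) The derivative equals $\partial_\tau(\tau^2\sigma^2/2)+\tau\,c(v-\tau)^2$, and both terms are positive.

(iii) Let $\eta^*$ be the energy and let $Z:=\nabla\eta^*(S)-\nabla\eta^*(\overline V)$. Differentiating $f(S)-f(V)=\sigma(S-V)$ gives $(Df(S)-\sigma)\,\partial_\tau S=\partial_\tau\sigma\,(S-V)$. So the left-hand side of \eqref{f:dip} equals
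\[
Z\cdot(Df(S)-\sigma)\,\partial_\tau S-\partial_\tau\sigma\,\eta(S|\overline V)
=\partial_\tau\sigma\,\big[Z\cdot(S-V)-\eta(S|\overline V)\big].
\]
By the definition of relative entropy, the last bracket is $\eta(V|S)-\eta(V|\overline V)$.
\end{proof}

Fix now a $1$-shock with end states $U_l,U_r\in Q$, so that $U_r=S(U_l,\tau_0)$ with $\tau_0>0$, and let $\sigma_0:=\sigma(U_l,\tau_0)$ be its speed. We set
\[
F_l(V,s):=q(V|U_l)-s\,\eta(V|U_l),\qquad F_r(V,s):=q(V|U_r)-s\,\eta(V|U_r).
\]
As in \cite{Vas16}, the curve will move at a speed slightly below $c_1(U_l)$ when the solution is close to $U_l$. Otherwise it will move quickly to the left.

\begin{lemma}\label{l:diss}
There are $a,\kappa>0$, an interval $J=[-\Lambda,\sigma^*]\subset(-\infty,0)$, and a continuous function $b\colon K\to J$, constant on $\{c_1\in J\}$, such that
\begin{equation}\label{f:diss}
D:=a\,F_r(V_+,s)-F_l(V_-,s)\le-\kappa\,|s-\sigma_0|^2
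\end{equation}
whenever $V_\pm\in Q$, the triple $(V_-,V_+,s)$ is admissible, and $s$ lies between $b(V_-)$ and $b(V_+)$.
\end{lemma}

\begin{proof}
Let $\tau_1:=v_l-v_0/2$. For $|V-U_l|\le v_0/4$ and $0\le\tau\le\tau_1$, consider the smooth function
\[
\Phi(V,\tau):=F_r\big(S(V,\tau),\sigma(V,\tau)\big).
\]
We have $\Phi(U_l,\tau_0)=0$. By Lemma~\ref{l:hug}(ii) and (iii), with $\overline V=U_r$, it follows that $\Phi(U_l,\tau)\le-\gamma|\tau-\tau_0|^2$.

Since $F_r(\cdot,s)$ vanishes to second order at $U_r$ for every $s$, the gradient of $\Phi$ vanishes at $(U_l,\tau_0)$. Hence $|\nabla_V\Phi|\le C(|V-U_l|+|\tau-\tau_0|)$, and Young's inequality gives
\begin{equation}\label{f:Phi}
\Phi(V,\tau)\le-\gamma|\tau-\tau_0|^2+C|V-U_l|^2 .
\end{equation}

Moreover $F_r(U_l,c_1(U_l))=\Phi(U_l,0)<0$. So we can choose $\sigma^*\in(\sigma_0,c_1(U_l))$ with $F_r(U_l,\sigma^*)<0$. As $|\sigma^*|>c(v_l)$, the Hessian of $F_l(\cdot,\sigma^*)$ at $U_l$ is positive definite. Also, $F_l$ is nonincreasing in $s$. Therefore there is an open ball $N$, centered at $U_l$ and of radius less than $v_0/4$, such that for $V\in N$ and $s\le\sigma^*$,
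\begin{equation}\label{f:N}
c_1(V)>\sigma^*,\qquad F_r(V,\sigma^*)\le-\gamma,\qquad F_l(V,s)\ge\gamma|V-U_l|^2 .
\end{equation}

Choose $\Lambda>\max\{C_0+1,|\sigma_0|\}$, with $C_0$ as in \eqref{f:equiv}. Let $N'$ be the concentric ball of half the radius. Let $b\colon K\to J$ be continuous, equal to $\sigma^*$ in $N'$ and to $-\Lambda$ outside $N$. By \eqref{f:N}, $b=-\Lambda$ on $\{c_1\in J\}$.

Since $s\in J$, the quantities $F_r(V_+,s)$ and $|s-\sigma_0|$ are bounded. We distinguish four cases.

\smallskip
\textit{Case 1: $V_-=V_+\in N'$.} Then $s=\sigma^*$, and \eqref{f:N} gives $D\le-a\gamma$.

\smallskip
\textit{Case 2: $V_-\in N'$ and $V_+\ne V_-$.} By Lemma~\ref{l:hug}(i), $F_r(V_+,s)=\Phi(V_-,\tau)$ and $s=\sigma(V_-,\tau)$, with $0<\tau\le v_--v_0\le\tau_1$. If $a$ is small, \eqref{f:Phi} and \eqref{f:N} give
\[
D\le-a\gamma\big(|\tau-\tau_0|^2+|V_--U_l|^2\big).
\]
We conclude because $|s-\sigma_0|\le C(|\tau-\tau_0|+|V_--U_l|)$.

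\smallskip
\textit{Case 3: $V_-\in N\setminus N'$.} By \eqref{f:N}, $F_l(V_-,s)\ge\gamma$. Hence $D\le-\gamma/2$ if $a$ is small.

\smallskip
\textit{Case 4: $V_-\notin N$.} If $V_+$ belonged to $N$, Lemma~\ref{l:hug}(i) would give $s>c_1(V_+)>\sigma^*$, which is impossible. Hence $b(V_\pm)=-\Lambda$ and $s=-\Lambda$. By \eqref{f:equiv}, $F_l(V_-,s)\ge\eta(V_-|U_l)\ge\gamma$, and again $D\le-\gamma/2$ if $a$ is small.

\smallskip
It remains to fix $a$ as required in Cases 2--4, and then to take $\kappa$ small.
\end{proof}

\medskip
Let $\overline U$ be the Lax solution of a Riemann problem for \eqref{f:psys}, with datum $\overline U_0$ jumping at $x=0$. We assume that it contains no vacuum. Enlarging $Q$, we may suppose that it takes values in $Q$. It consists of a $1$-wave in $\{x<0\}$, a middle state $U_m$, and a $2$-wave in $\{x>0\}$. Each wave is a shock, a rarefaction, or is absent (see \cite{Daf}).

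Let $\mathcal S\subset\{1,2\}$ be the set of families whose wave is a shock, and let $\sigma_n$, $n\in\mathcal S$, be their speeds. Given functions $h_n$, $n\in\mathcal S$, with $h_1<0<h_2$ for $t>0$, we denote by $\widehat U$ the function obtained from $\overline U$ by moving each shock from $x=\sigma_nt$ to $x=h_n(t)$.

\begin{theorem}[Stability of Riemann solutions]\label{t:stab}
Let $U$ be an entropy solution with values in $Q$ and datum $U_0$, and assume that $\eps:=\|U_0-\overline U_0\|_{L^2(\R)}<\infty$. Then there are Lipschitz functions $h_n$, $n\in\mathcal S$, with $h_n(0)=0$, such that for a.e.\ $t>0$
\begin{equation}\label{f:stab1}
\|U(t)-\widehat U(t)\|_{L^2(\R)}^2+\sum_{n\in\mathcal S}\int_0^t|\dot h_n-\sigma_n|^2\,dt'\le C\eps^2 .
\end{equation}
Consequently, for a.e.\ $t>0$,
\begin{equation}\label{f:stab2}
\|U(t)-\overline U(t)\|_{L^2(\R)}^2\le C\big(\eps^2+\sqrt t\,\eps\big).
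\end{equation}
The constant $C$ depends only on $p$, $Q$ and $\overline U$.
\end{theorem}

\begin{proof}
If $1\in\mathcal S$, we apply Lemma~\ref{l:diss} to the $1$-shock and obtain $a_1$, $\kappa_1$, $J$ and $b$. Since $J\subset(-\infty,0)$ does not meet $c_2(K)$, Theorem~\ref{t:curve} provides a curve $h_1$ satisfying \eqref{f:fil}. In particular $h_1(t)\le\sigma^*t<0$ for $t>0$.

The map $(v,u)(t,x)\mapsto(v,-u)(t,-x)$ preserves entropy solutions and exchanges the two families. If $2\in\mathcal S$, it gives in the same way $a_2$, $\kappa_2$ and a curve $h_2>0$.

Define a weight $\omega$ by setting $\omega=1/a_1$ in $\{x<h_1(t)\}$ if $1\in\mathcal S$, $\omega=1/a_2$ in $\{x>h_2(t)\}$ if $2\in\mathcal S$, and $\omega=1$ elsewhere. Let
\[
\A:=\omega\,\big(\eta(U|\widehat U),\ q(U|\widehat U)\big).
\]

Away from the curves $h_n$, the weight is locally constant and $\widehat U=(\widehat v,\widehat u)$ is a locally Lipschitz solution in $\{t>0\}$. There the product rule gives the relative entropy identity (see \cite{DiP79,CFL})
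\[
\Div\A=\omega\Div\A_{E^*}-\omega\,\partial_x\widehat u\,\big[p(v)-p(\widehat v)-p'(\widehat v)(v-\widehat v)\big].
\]
The right-hand side is nonpositive, because $p$ is convex and $\partial_x\widehat u\ge0$ in rarefaction waves of either family.

Near the graph of $h_1$, the field $\A$ coincides on each side with a field $\A_E$. The left pair is $1/a_1$ times the relative pair at $U_l$, and the right pair is the relative pair at $U_r=U_m$. By \eqref{f:GG} and \eqref{f:trE}, the part of $\Div\A$ carried by this graph is
\[
\Big[F_r(U_+,\dot h_1)-\frac1{a_1}F_l(U_-,\dot h_1)\Big]\,dt .
\]
The triple $(U_-,U_+,\dot h_1)$ is admissible, and by \eqref{f:fil} the speed $\dot h_1$ lies between $b(U_-)$ and $b(U_+)$. So Lemma~\ref{l:diss} applies. Treating $h_2$ in the same way, we conclude that
\begin{equation}\label{f:divA}
\Div\A\le-\gamma\sum_{n\in\mathcal S}|\dot h_n-\sigma_n|^2\,dt\qquad\text{in }\{t>0\},
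\end{equation}
where the $n$-th term is carried by the graph of $h_n$.

Let $\vartheta_r(t,x):=\min\{1,(r-|x|-C_0t)^+\}$. By \eqref{f:equiv}, $\A\cdot\nabla\vartheta_r\le0$. We test \eqref{f:divA} with $\vartheta_r$ times a cut-off in time. For a.e.\ $0<t_1<t$ this yields
\[
\int_\R(A_0\vartheta_r)(t,x)\,dx
+\gamma\sum_{n\in\mathcal S}\int_{t_1}^t|\dot h_n-\sigma_n|^2\,\vartheta_r(t',h_n(t'))\,dt'
\le\int_\R(A_0\vartheta_r)(t_1,x)\,dx .
\]
As $t_1\to0$, we have $U(t_1)\to U_0$ and $\widehat U(t_1)\to\overline U_0$ in $L^2_{\rm loc}$. So the essential upper limit of the right-hand side is at most $C\eps^2$. Letting $r\to\infty$ and using \eqref{f:equiv}, we obtain \eqref{f:stab1}.

Finally, by the Cauchy--Schwarz inequality,
\[
\|\widehat U(t)-\overline U(t)\|_{L^2}^2\le C\sum_{n\in\mathcal S}|h_n(t)-\sigma_nt|\le C\sqrt t\,\eps ,
\]
and \eqref{f:stab2} follows.
\end{proof}

\begin{corollary}[Uniqueness]\label{c:uniq}
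Assume that a Riemann problem for \eqref{f:psys} has a Lax solution $\overline U$ without vacuum. Then $\overline U$ is its only entropy solution with values in a compact subset of $(0,\infty)\times\R$.
\end{corollary}

\begin{proof}
Choose $Q$ containing the values of both solutions, and apply \eqref{f:stab2} with $\eps=0$.
\end{proof}

\begin{remark}
If the density is bounded above and away from zero, the passage between Eulerian and Lagrangian coordinates is bi-Lipschitz, and it preserves weak solutions and entropy productions \cite{Wag}. Hence Corollary~\ref{c:uniq} also holds, in this class, for the isentropic Euler equations in Eulerian form.
\end{remark}

\begin{example}
The selection in \eqref{f:fil} cannot be fixed in advance. Let $U$ be the $1$-shock $(U_l,U_r,\sigma_0)$ itself, and let $b$ be as in Lemma~\ref{l:diss}. Then $b(U_l)=\sigma^*$, and $b(U_r)=-\Lambda$ because $c_1(U_r)<\sigma^*$. By \eqref{f:stab1}, the curve is $h(t)=\sigma_0t$. Hence \eqref{f:fil} forces
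\[
\lambda=\frac{\Lambda+\sigma_0}{\Lambda+\sigma^*}.
\]
This value lies strictly between the one-sided selections $0$ and $1$. For large $\Lambda$ it also differs from the value $1/2$, which corresponds to the standard pairing of \cite{Anz,CF99}.
\end{example}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AMT24} F.~Ancona, E.~Marconi, L.~Talamini, preprint on a Liouville-type theorem and the regularity of $L^\infty$ solutions of $2\times2$ systems, arXiv, 2024.

\bibitem{AMT26} F.~Ancona, E.~Marconi, L.~Talamini, \emph{On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with $\gamma=3$}, arXiv:2601.03739.

\bibitem{Anz} G.~Anzellotti, \emph{Pairings between measures and bounded functions and compensated compactness}, Ann. Mat. Pura Appl. \textbf{135} (1983).

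\bibitem{BJ} F.~Bouchut, F.~James, \emph{One-dimensional transport equations with discontinuous coefficients}, Nonlinear Anal. \textbf{32} (1998).

\bibitem{BDL} A.~Bressan, C.~De Lellis, \emph{A remark on the uniqueness of solutions to hyperbolic conservation laws}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

\bibitem{CKV} G.~Chen, S.~G.~Krupa, A.~Vasseur, \emph{Uniqueness and weak-BV stability for $2\times2$ conservation laws}, Arch. Ration. Mech. Anal. \textbf{246} (2022).

\bibitem{CF99} G.-Q.~Chen, H.~Frid, \emph{Divergence-measure fields and hyperbolic conservation laws}, Arch. Ration. Mech. Anal. \textbf{147} (1999).

\bibitem{CF01} G.-Q.~Chen, H.~Frid, \emph{Uniqueness and asymptotic stability of Riemann solutions for the compressible Euler equations}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem{CFL} G.-Q.~Chen, H.~Frid, Y.~Li, \emph{Uniqueness and stability of Riemann solutions with large oscillation in gas dynamics}, Comm. Math. Phys. \textbf{228} (2002).

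\bibitem{CDM} G.~Crasta, V.~De Cicco, A.~Malusa, \emph{Pairings between bounded divergence-measure vector fields and BV functions}, arXiv:1902.06052.

\bibitem{Daf79} C.~M.~Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. \textbf{70} (1979).

\bibitem{Daf} C.~M.~Dafermos, \emph{Hyperbolic conservation laws in continuum physics}, 4th ed., Springer, 2016.

\bibitem{DOW} C.~De Lellis, F.~Otto, M.~Westdickenberg, \emph{Structure of entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal. \textbf{170} (2003).

\bibitem{DiP79} R.~J.~DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. \textbf{28} (1979).

\bibitem{DiP83} R.~J.~DiPerna, \emph{Convergence of approximate solutions to conservation laws}, Arch. Ration. Mech. Anal. \textbf{82} (1983).

\bibitem{Gol} W.~Golding, \emph{Unconditional regularity and trace results for the isentropic Euler equations with $\gamma=3$}, SIAM J. Math. Anal. \textbf{55} (2023).

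\bibitem{KV16} M.-J.~Kang, A.~Vasseur, \emph{Criteria on contractions for entropic discontinuities of systems of conservation laws}, Arch. Ration. Mech. Anal. \textbf{222} (2016).

\bibitem{KV21} M.-J.~Kang, A.~Vasseur, \emph{Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems}, Invent. Math. \textbf{224} (2021).

\bibitem{Kru} S.~G.~Krupa, \emph{Finite time stability for the Riemann problem with extremal shocks for a large class of hyperbolic systems}, J. Differential Equations \textbf{273} (2021).

\bibitem{LV} N.~Leger, A.~Vasseur, \emph{Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations}, Arch. Ration. Mech. Anal. \textbf{201} (2011).

\bibitem{Pan} E.~Yu.~Panov, \emph{Existence of strong traces for quasi-solutions of multidimensional conservation laws}, J. Hyperbolic Differ. Equ. \textbf{4} (2007).

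\bibitem{PT} B.~Perthame, A.~E.~Tzavaras, \emph{Kinetic formulation for systems of two conservation laws and elastodynamics}, Arch. Ration. Mech. Anal. \textbf{155} (2000).

\bibitem{Ser} D.~Serre, \emph{La compacit\'e par compensation pour les syst\`emes hyperboliques non lin\'eaires de deux \'equations \`a une dimension d'espace}, J. Math. Pures Appl. \textbf{65} (1986).

\bibitem{Tal} L.~Talamini, \emph{Strong time regularity and decay of $L^\infty$ solutions to $2\times2$ systems of conservation laws}, arXiv preprint, 2025.

\bibitem{Vas01} A.~Vasseur, \emph{Strong traces for solutions of multidimensional scalar conservation laws}, Arch. Ration. Mech. Anal. \textbf{160} (2001).

\bibitem{Vas16} A.~Vasseur, \emph{Relative entropy and contraction for extremal shocks of conservation laws up to a shift}, Contemp. Math. \textbf{666} (2016).

\bibitem{Wag} D.~H.~Wagner, \emph{Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions}, J. Differential Equations \textbf{68} (1987).

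\end{thebibliography}

\end{document}
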